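\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}[theorem]{Result}
\def\PG{\mathrm{PG}}
\def\F{\mathbb{F}}
\def\B{\mathcal{B}}
\def\Tr{\mathrm{Tr}}
\def\adj{\mathrm{adj}\,}
\def\e{\varepsilon}
\def\ph{\varphi}
\title{A proof of the linearity conjecture for $k$-blocking sets in $\PG(n,q)$, $q$ arbitrary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every small minimal $k$-blocking set in $\PG(n,q)$ is linear, for all $n$ and $k$ and every prime power $q$. This settles the linearity conjecture. The planar case was recently treated by Sziklai, apart from the sets with $p^e=3$ or $4$, where $e$ is the exponent. We give a proof for all exponents, and we reduce the general case to the planar one without any condition on the field.
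\end{abstract}

\section{Introduction and preliminaries}

Let $q=p^h$ with $p$ prime, and let $1\leq k<n$. A set $B$ of points of $\PG(n,q)$ is a \emph{$k$-blocking set} if no $(n-k)$-space is disjoint from it. It is \emph{minimal} if none of its points can be removed, and \emph{small} if $|B|<3(q^k+1)/2$. In a plane we simply speak of blocking sets.

If $U$ is a subspace of $\F_q^{n+1}$ over a subfield $\F_{q_0}$, then
$$\B(U)=\{\langle u\rangle_{\F_q}: u\in U,\ u\neq 0\}$$
is called an \emph{$\F_{q_0}$-linear set}. When $|U|>q^k$, every $\F_q$-subspace of codimension $k$ contains a non-zero vector of $U$, so $\B(U)$ is a $k$-blocking set. These examples go back to Lunardon \cite{lun} and to Polito and Polverino \cite{pp}. The \emph{linearity conjecture}, stated by Sziklai in \cite{sz08}, asserts that there are no other small minimal examples.

Lavrauw, Storme and Van de Voorde \cite{lsv} proved this in $\PG(n,q^3)$, $p\geq 7$, for sets meeting every $(n-k)$-space in $1\pmod q$ points. We prove the whole conjecture.

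\begin{theorem}\label{main}
Every small minimal $k$-blocking set in $\PG(n,q)$, $q=p^h$, $p$ prime, $h\geq1$, is $\F_p$-linear.
\end{theorem}

For odd $q$ and $k=1$ the bound on the size cannot be raised, since the projective triangle has $3(q+1)/2$ points and is not linear. We deduce Theorem \ref{main} from its planar case.

\begin{theorem}\label{plane}
Let $B$ be a small minimal blocking set in $\PG(2,q)$, other than a line, and let $P=p^e$ be the largest power of $p$ such that all lines meet $B$ in $1\pmod P$ points. Then $q=P^t$ for some integer $t$, and $B=\B(U)$ for an $\F_P$-subspace $U$ of dimension $t+1$.
\end{theorem}

\subsection{Known characterisation results}

The integer $e$ is the \emph{exponent} of $B$; in higher dimensions it is defined by means of the $(n-k)$-spaces. The only theorem on blocking sets that we assume is the following.

\begin{result}\label{szonyi}\cite{szonyi}
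Every line meets a small minimal blocking set of $\PG(2,q)$ in $1\pmod p$ points.
\end{result}

The conjecture was studied over $\F_p$ in \cite{blok,sw}, over $\F_{p^2}$ in \cite{szonyi,weiner}, and over $\F_{p^3}$ in \cite{pol,stw,lsv,hm}. For planar sets of R\'edei type it was proved in \cite{bbbss,ball,szdir}. The strongest results known to us are the next two, of which the first is a recent preprint.

\begin{result}\cite{sz26}
Theorem \ref{plane} holds if $P\neq 3,4$.
\end{result}

\begin{result}\cite{vdv}
If the conjecture holds in $\PG(2,p^h)$, then it holds for $k$-blocking sets of exponent $e$ in $\PG(n,p^h)$, provided that $p^e\geq h/e+11$, or that $k=1$ and $p^e\geq 7$.
\end{result}

These leave open the planar cases $P=3,4$ and the small values of $P$ in higher dimensions. For $k>1$ they leave open every $P$ as soon as $h$ is large.

Our starting point in the plane is due to Sziklai \cite{sz26}. This includes the substance of Lemmas \ref{redei}--\ref{short}, the first step of the towers defined below, the polynomial $S$ for $P=2$, and the aim of reaching a formula that is multilinear in the Frobenius powers of the variables. We include proofs of everything we use. Sziklai extracts the largest Frobenius powers first and interpolates at the $(P+1)$-secants. We extract the smallest ones first, and the estimates in Lemmas \ref{degree}, \ref{lift} and \ref{extend} are strong enough to include $P=3,4$. The recovery of $U$ is also different. The planar set in Section \ref{reduction} is a variant of the cone constructions of \cite{sw,mps}.

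\subsection{Functions that are linear over the $P$-th powers}

Let $P>1$ be a power of $p$, let $K$ be $\F_q$ or a purely transcendental extension of it, and let $x,\e,u,u_1,u_2,\ldots$ be vectors of three indeterminates. For a vector or matrix $w$, we write $w^{[r]}$ for its entrywise $r$-th power. The entries of a \emph{vector} or \emph{matrix of forms} are homogeneous in $x$ of one degree. A polynomial vector is \emph{primitive} if its entries have no common factor. We use the dot and cross products, and put $\partial_a=\sum a_i\,\partial/\partial x_i$.

A function is \emph{$P$-linear} if it equals $c\cdot x$ with $c\in K(x^{[P]})^3$, and a vector is $P$-linear if its entries are. A vector $w$ over $K(x)$ is \emph{stationary along} $a\in K(x^{[P]})^3$ if
$$w(x)\times w(x+\tau a)\equiv 0\pmod{\tau^P}.$$
We need three elementary facts.

\begin{itemize}
\item[(F1)] Let $P\geq3$. The monomials $x_ix_j$ are independent over $K(x^{[P]})$, so a quadratic form over this field that vanishes at $x$ is zero. Consequently, if $w$ and $\rho w$ are both $P$-linear and $w\times\partial_\e w\neq0$, then $\rho\in K(x^{[P]})$. Indeed, writing $w=Mx$ and $\rho w=M'x$, we get $M\e\times M'\e=0$, where $M$ has rank at least $2$.

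\item[(F2)] Let $Hw=Mx$, with $H\in\F_q[x]$ squarefree, $w$ a polynomial vector and $M$ a matrix over $K[x^{[P]}]$. Then $H^P$ divides the $2\times2$ minors of $M$. Indeed, $M\e=(\partial_\e H)w+H\partial_\e w$, so $H$ divides these minors, and they lie in $K[x^{[P]}]$.

\item[(F3)] If $w$ is not stationary along $a$, then the first non-zero term of $w(x)\times w(x+\tau a)$ has order $\kappa$ in $\tau$, where $\kappa\leq P/p$ is a power of $p$. Indeed, let $D_if$ be the coefficient of $\tau^i$ in $f(x+\tau a)$. Then $D_iD_j=\binom{i+j}{i}D_{i+j}$ for $i+j<P$, and $\kappa$ is the least $i>0$ such that $D_i$ does not annihilate all ratios of entries of $w$.
\end{itemize}

\begin{lemma}\label{straight}
Let $Z$ be a $3\times3$ matrix of forms over $K$, of rank $2$, with $Zx=0$.
\begin{enumerate}
\item[(1)] If $Z\e$ is not stationary along $\e$, then the first non-zero coefficient $\Gamma(\e)$ of $Z(x)\e\times Z(x+\tau\e)\e$ satisfies $\Gamma(\e+sx)=\Gamma(\e)$ for all scalars $s$.
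\item[(2)] If $Z\e$ is stationary along $\e$, then $\rho Z\e=L(x\times\e)$ for a homogeneous $\rho\in K(x)^*$ and a matrix $L$ over $K(x^{[P]})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\e'=\e+sx$ and $\tau'=\tau/(1+s\tau)$. Then $x+\tau\e'=(1+s\tau)(x+\tau'\e)$ and $\e'=(1-s\tau')\e+s(x+\tau'\e)$. So $Z(x+\tau\e')\e'$ equals $Z(x+\tau'\e)\e$ up to a factor that is $1$ modulo $\tau$.

(2) It suffices to take $x=(X,Y,1)$ and $\e=(1,\mu,0)$. Put $c=Y-\mu X$, so that $x\times\e=(-\mu,1,-c)$. Translation by $\tau\e$ adds $\tau$ to $X$ and fixes $\mu$ and $c$. Hence the ratios of the entries of $Z\e$ lie in $K(X^P,\mu,c)$, and $Z\e=fF$ with $F$ primitive over $K[X^P,\mu,c]$. This ring contains all $P$-th powers of $K[X,\mu,c]=K[X,Y,\mu]$. So $F$ is primitive over the latter ring too, and $f$ is a polynomial. Since $Z$ has rank $2$, $f$ lies in $K[X,Y]$, and $F$, written in $X,Y,\mu$, has degree $1$ in $\mu$.

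Using $c^P=Y^P-\mu^PX^P$, write an entry of $F$ as a polynomial in $\mu,c$ over $K(X^P,Y^P)$, of degree less than $P$ in $c$. Let $F_d(\mu,c)$ be its homogeneous part of highest degree $d$. After substituting $c=Y-\mu X$, the coefficient of $\mu^d$ is $F_d(1,-X)$. This is non-zero, because $1,X,\ldots,X^{P-1}$ are independent over $K(X^P,Y^P)$. So $d\leq1$, as required.
\end{proof}

\begin{lemma}\label{degree}
Let $\ph$ be a primitive vector of forms of degree $\delta$ over $K$, and let $\sigma$ be a power of $p$. Suppose that $E$ is a $3\times3$ matrix of forms of degree $m+\sigma$, of rank $2$, with $E\ph=0$ and $E^Tx^{[\sigma]}=0$. If $0\neq G\in K[x,u]$ is homogeneous of degree $\gamma$ in $x$ and $s$ in $u$, and $G(x,u+\tau\ph)=G(x,u)$, then $\gamma\geq s(\delta-m)$.
\end{lemma}
\begin{proof}
For an indeterminate vector $w$, the equation $u\times\ph=E^Tw$ determines $u$ modulo $\ph$. One solution is $u=e_i\times E^Tw/\ph_i$, where $e_i$ is any unit vector with $\ph_i\neq0$. As $\ph$ is primitive, $G'(x,w):=G(x,u)$ is therefore a polynomial. It is non-zero since $E$ has rank $2$. Its degree is $s$ in $w$ and $\gamma+s(m+\sigma-\delta)$ in $x$. For an indeterminate vector $a$ we have
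$$G'(x,a^{[\sigma]})=G'(x,(a-x)^{[\sigma]}).$$
This non-zero polynomial in $x$ vanishes to order at least $s\sigma$ at $x=a$, so its degree is at least $s\sigma$.
\end{proof}

\section{Reduction to the plane}\label{reduction}

Call a $k$-blocking set in $\PG(n,q)$ \emph{good} if it contains $\B(U)$ for an $\F_p$-subspace $U$ with $|U|>q^k$. A good minimal $k$-blocking set equals $\B(U)$. In this section we assume Theorem \ref{plane}, so that all small planar blocking sets are good.

\begin{lemma}\label{hyper}
Every small $1$-blocking set $B$ in $\PG(n,q)$ is good.
\end{lemma}
\begin{proof}
We may assume that $B$ contains no line. Write vectors as $(a,z)\in\F_q\times\F_q^n$, with $b=\langle(1,0)\rangle\in B$. Let $Q=q^m$ with $m>7^{2n}$, let $\F_Q=\F_q(\zeta)$, and let $\Tr$ be the trace from $\F_Q$ to $\F_q$. Take $\alpha,\beta\in\F_Q^n$ whose $2n$ coordinates are the elements $\zeta^{7^i}$, $0\leq i<2n$. They satisfy no non-trivial polynomial relation of degree at most $6$ over $\F_q$. Put
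$$\pi(z)=(\alpha\cdot z,\beta\cdot z),\qquad \omega(z,z')=\det(\pi(z),\pi(z')).$$
For independent $z,z'\in\F_q^n$ we have $\omega(z,z')\neq0$. As a polynomial in $\alpha,\beta$, it is an irreducible quadratic form, and it determines $\langle z,z'\rangle$. Define
$$B'=\{\langle(1,0,0)\rangle\}\cup\{\langle(a,\pi(z))\rangle: a\in\F_Q,\ z\neq0,\ \langle(\Tr\, a,z)\rangle\in B\}$$
in $\PG(2,Q)$. Then $|B'|=1+(|B|-1)Q/q\leq 1+3Q/2$. A line missing $\langle(1,0,0)\rangle$ has an equation $X=sY+s'Z$. It meets $B'$, because the hyperplane $a=\Tr((s\alpha+s'\beta)\cdot z)$ of $\PG(n,q)$ meets $B\setminus\{b\}$. Hence $B'$ is a small blocking set, and it contains a set $\B(U)$ with $|U|>Q$.

Let $\bar U$ be the projection of $U$ onto the last two coordinates. Its non-zero elements have the form $c\,\pi(z)$, $c\in\F_Q^*$. The points $\langle z\rangle$ that occur cannot be linearly independent. Otherwise, calling them $\langle z_i\rangle$, we could choose $a_i$ with $\langle(a_i,z_i)\rangle\notin B$ and $s$ with $\Tr(s\,\alpha\cdot z_i)=a_i$ for all $i$, and the line $X=sY$ would miss $\B(U)$.

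Let $w_i=c_i\pi(z_i)\in\bar U$, $i=1,2,3$, define three distinct points and have sum zero. Then
\begin{equation}\label{ratio}
c_1:c_2:c_3=\omega(z_2,z_3):\omega(z_3,z_1):\omega(z_1,z_2).
\end{equation}
Suppose that $z_1,z_2,z_3$ are independent. Then some $w=c\,\pi(z)\in\bar U$ defines a fourth point. Let $w+w_i$ be a multiple of $\pi(z_i')$. Applying (\ref{ratio}) to $w_i,w,-w-w_i$, we see that
$$\omega(z_j,z_l)\,\omega(z_i',z_i)/\omega(z,z_i')$$
has the same value for the three cyclic permutations $(i,j,l)$ of $(1,2,3)$. These equalities amount to relations of degree $6$, so they hold for indeterminate $\alpha,\beta$. In lowest terms this rational function has at most two prime factors in its numerator, so one of the three distinct primes $\omega(z_j,z_l)$ cancels. The function is then a single prime, and so at least two of them cancel against their denominators $\omega(z,z_i')$. Thus $\langle z\rangle$ lies on two sides of the triangle $z_1z_2z_3$, a contradiction.

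So $z_1,z_2,z_3$ are dependent, and (\ref{ratio}) gives $c_1/c_2\in\F_q$. As $\B(\bar U)$ has at least two points, we may multiply $U$ by a scalar so that $\bar U\subseteq\pi(\F_q^n)$. The additive map $(a,\pi(z))\mapsto(\Tr\, a,z)$ on $U$ has a kernel of size at most $Q/q$. Its image $U'$ satisfies $|U'|>q$ and $\B(U')\subseteq B$.
\end{proof}

\begin{lemma}\label{allk}
Every small $k$-blocking set $B$ in $\PG(n,q)$ is good.
\end{lemma}
\begin{proof}
A hyperplane of $\PG(n,q^k)$ meets the subgeometry $\PG(n,q)$ in a subspace of codimension at most $k$. So $B$ is a small $1$-blocking set of $\PG(n,q^k)$. By Lemma \ref{hyper} it contains $\B(U)$, with $U\subseteq\F_{q^k}^{n+1}$ and $|U|>q^k$. In particular $\B(U)$ has at least two points. Let $cb,c'b'\in U$ define distinct points, where $b,b'\in\F_q^{n+1}$. Their sum is again a multiple of a vector over $\F_q$, so $c/c'\in\F_q$. Hence a scalar multiple of $U$ lies in $\F_q^{n+1}$.
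\end{proof}

\section{Some bounds and identities in the plane}

From now on we work under the following assumption.
\begin{itemize}
\item[(B)] $B$ and $P$ are as in the hypothesis of Theorem \ref{plane}.
\end{itemize}
By Result \ref{szonyi}, $p\leq P<q$. Counting along the lines through a point outside $B$ gives $|B|=q+P\delta+1$, with $0<P\delta\leq q/2$. We fix a vector $b$ for each point of $B$, write $b^\perp$ for the line $b\cdot x=0$ of the dual plane, and consider the R\'edei polynomial
$$R=\prod_{b\in B}b\cdot x.$$

\begin{lemma}\label{redei}
There is a vector $\ph$ of forms of degree $\delta$ over $\F_q$ such that, with
$$v=\ph^{[P]},\qquad y=x^{[q/P]},\qquad g=v\times x,\qquad A=\ph\times y,$$
we have $R=x^{[q]}\cdot g=-x\cdot A^{[P]}$. The vectors $\ph,g,A$ are primitive. On $b^\perp$ we have $b\cdot v=0$, $g=\psi_b\,b$ and $A=T_b\,b^{[1/P]}$, for non-zero forms $\psi_b$ and $T_b$.
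\end{lemma}
\begin{proof}
As $R$ vanishes on $\F_q^3$, it lies in the ideal generated by the entries of $x\times x^{[q]}$. So $R=x^{[q]}\cdot g$, with $x\cdot g=0$ and $\deg g=P\delta+1<q$. For $a\in\F_q^3$ we get
$$R(a+\tau e_i)=(\tau^q-\tau)\,g_i(a+\tau e_i).$$
The left side is zero, or it splits over $\F_q$ with all multiplicities $1\pmod P$. Hence $g_i(a+\tau e_i)\in\F_q[\tau^P]$. Since $\deg g<q$, all exponents of $x_i$ in $g_i$ are multiples of $P$. A monomial of $x_ig_i$ also occurs in some other $x_jg_j$ and has degree $2\pmod P$, so its exponents are $1,1,0$ modulo $P$. Thus $g=N^{[P]}x$ for a matrix $N$ with zero diagonal. It is alternating because $x\cdot g=0$, which gives $\ph$.

Since $R$ is squarefree, $A$ and $\ph$ are primitive. On $b^\perp$ the vectors $x,x^{[q]}$ are independent and $\det(x,x^{[q]},v)=R=0$, so $b\cdot v=0$. This gives the stated shapes of $g$ and $A$. Moreover $\psi_b\neq0$, as on a line $x$ is not proportional to a vector of $p$-th powers. A common factor of the entries of $g$ would divide $R$, so $g$ is primitive.
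\end{proof}

Note that $\nabla R=-A^{[P]}$. If the line with coordinates $a\in\F_q^3$ meets $B$ in $Pr+1$ points, then $R$ vanishes to order $Pr+1$ at $a$. By Euler's formula, $A$ vanishes there to order exactly $r$. We call $r$ the \emph{weight} of the line, and the line a \emph{secant} if $r>0$. At a secant, $\ph(a)$ is a multiple of $a^{[1/P]}$, so $g(a)=0$.

\begin{lemma}\label{theta}
There is a non-zero form $\theta$ of degree $q/P-(P-2)\delta-2$ with
$$\det(y,\ph,\partial_\e\ph)=\theta\,(g\cdot\e),\qquad A\times\partial_\e A=\theta\,(g\cdot\e)\,y.$$
\end{lemma}
\begin{proof}
The two identities are equivalent. On $b^\perp$, the vectors $y,\ph,\partial_v\ph$ are all orthogonal to $b^{[1/P]}$. So $R$ divides $\det(y,\ph,\partial_v\ph)$, which has degree $q/P+(P+2)\delta-1<|B|$ and is therefore zero. Thus $\det(y,\ph,\partial_\e\ph)$ vanishes for $\e=v$ and for $\e=x$, and is divisible by $g\cdot\e$. If $\theta=0$, then $\partial_\e A=0$, since $A$ is primitive. Then $A$ is a vector of $p$-th powers and all weights are divisible by $p$, against the choice of $P$.
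\end{proof}

Call $b$ \emph{ordinary} if $\theta$ does not vanish identically on $b^\perp$. All but at most $\deg\theta$ points of $B$ are ordinary. Write $b^{[1/P]}\cdot\ph=(b\cdot x)h_b$, with $\deg h_b=\delta-1$. Lemma \ref{theta} gives
\begin{equation}\label{online}
\theta\psi_b=-T_bh_b\quad\mbox{on }b^\perp.
\end{equation}

\begin{lemma}\label{count}
Let $b$ be ordinary. On $b^\perp$, the zeros of $T_b$ are the secants through $b$. At a secant of weight $r$, the order of $T_b$ is $r$ and that of $h_b$ is at least $r-1$. There are at least $q/P+1$ secants through $b$.
\end{lemma}
\begin{proof}
The claims on $T_b$ follow from $T_b^P=-R/(b\cdot x)$ on $b^\perp$. The claim on $h_b$ follows on dividing
$$A\times b^{[1/P]}=(b\cdot x)h_b\,y-(b\cdot x)^{q/P}\ph$$
by $b\cdot x$ and restricting to $b^\perp$. By (\ref{online}), $h_b\neq0$ there. Summing over the secants through $b$, we obtain $\sum r=q/P+\delta$ and $\sum(r-1)\leq\delta-1$.
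\end{proof}

\begin{lemma}\label{short}
We have $q=P^t$ with $t\geq2$. There is a vector $o\in\F_q^3$ such that $\ph(o)$ is a non-zero multiple of $o^{[1/P]}$, $\theta(o)\neq0$, and $\e\mapsto\partial_\e A(o)$ has rank $2$.
\end{lemma}
\begin{proof}
As $\delta<q/P$, Lemma \ref{count} yields a secant $o$ of weight $1$. The lowest form of $R(o+\e)$ is $-\e\cdot(\partial_\e A(o))^{[P]}$, and it is a product of $P+1$ distinct linear forms over $\F_q$. So the rank is $2$. As a binary form it involves only $X^{P+1},X^PY,XY^P,Y^{P+1}$. Moving three of its zeros to $0,1,\infty$ makes it a multiple of $X^PY-XY^P$, whence $\F_P\subseteq\F_q$. Finally, $A\times\partial_\e A$ has order exactly $1$ at $o$, and $g(o)=0$. By Lemma \ref{theta}, $\theta(o)\neq0$ and $g$ has order $1$ at $o$, so $\ph(o)\neq0$.
\end{proof}

\section{The proof of Theorems \ref{main} and \ref{plane}}

We treat $P\geq3$ and $P=2$ separately. The definitions and the two lemmas below serve both cases. We keep assumption (B), fix $o$ as in Lemma \ref{short}, and put
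$$q_i=q/P^i,\qquad y_i=x^{[q_i]}\qquad(1\leq i\leq t),$$
so that $y_1=y$ and $y_t=x$.

Let $V$ be the set of $P$-linear forms $w=c^{[P]}\cdot x\in\F_q[x]$ with $\partial_vw=0$, that is, with $c\cdot\ph=0$. For such a form put $Cw=c\cdot y_1$. Then $C(f^Pw)=f\,Cw$, $g\in V^3$ and $Cg=A$. On $b^\perp$ we have $x^{[q]}\equiv(T_b^P/\psi_b)\,x$ modulo $v$, as one sees by taking the cross product with $v$. Hence
\begin{equation}\label{Cline}
(Cw)^P=(T_b^P/\psi_b)\,w\quad\mbox{on }b^\perp.
\end{equation}

A \emph{tensor of length $i$} is a scalar- or vector-valued multilinear function $\Theta(u_1,\ldots,u_i)$ whose coefficients are forms in $\F_q[x]$ of one degree, $\deg\Theta$. In $\Theta^{[P]}$ the coefficients are raised to the power $P$ and the arguments are left alone.

A \emph{tower of height $j\leq t$} consists of vector-valued tensors $\Psi_1=\ph,\Psi_2,\ldots,\Psi_j$, with $\Psi_i$ of length $i-1$, and of forms $H_1,\ldots,H_{j-1}$ that do not vanish at $o$. Writing
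$$\delta_i=\deg\Psi_i,\qquad \Phi_i=\Psi_i\times y_i,\qquad \Lambda_i=\Phi_i(y_1,\ldots,y_{i-1}),$$
we require, for $i<j$:
\begin{itemize}
\item[(T1)] $H_i\Psi_i(u_1,\ldots,u_{i-1})=\Psi_{i+1}^{[P]}(x,u_1,\ldots,u_{i-1})$;
\item[(T2)] $H_i\Lambda_i\in V^3$.
\end{itemize}
We denote the matrix of $\e\mapsto\Psi_{i+1}^{[P]}(\e,u_1,\ldots,u_{i-1})$ by $M_i$, so that (T1) reads $H_i\Psi_i=M_ix$.

\begin{lemma}\label{tower}
A tower of height $j$ has the following properties, for $i\leq j$.
\begin{enumerate}
\item[(1)] If $i<j$, then $\Phi_{i+1}(\ph,y_2,\ldots,y_i)=0$ and $\Lambda_{i+1}=C(H_i\Lambda_i)$.
\item[(2)] On $b^\perp$, the vector $\Lambda_i$ is a multiple of $b^{[1/P^i]}$.
\item[(3)] $\Lambda_i(o)=0$, and $\e\mapsto\partial_\e\Lambda_i(o)$ has rank $2$.
\item[(4)] As a linear function of any one argument, the others being indeterminate, $\Psi_i$ has rank $3$ and $\Phi_i$ has rank $2$. In particular, no common factor of the entries of $\Phi_i$ involves an argument.
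\end{enumerate}
\end{lemma}
\begin{proof}
Put $f_i=\Psi_i(y_1,\ldots,y_{i-1})$, $N_i=\Psi_{i+1}(\,\cdot\,,y_2,\ldots,y_i)$ and $E_iu=N_iu\times y_{i+1}$. Then
$$H_if_i=N_i^{[P]}x,\quad f_{i+1}=N_iy_1,\quad H_i\Lambda_i=E_i^{[P]}x,\quad \Lambda_{i+1}=E_iy_1.$$
With (T2) this gives (1), and (2) follows by induction from (\ref{Cline}).

We prove (3) by induction, together with the claim that $f_i(o)$ is a non-zero multiple of $y_i(o)$. The case $i=1$ is Lemma \ref{short}. Assume both for $i<j$. Then $N_i(o)^{[P]}$ maps $o$ to a non-zero multiple of $y_i(o)$, and the map
$$\e\mapsto N_i(o)^{[P]}\e\times y_i(o)=H_i(o)\,\partial_\e\Lambda_i(o)$$
has rank $2$. So $N_i(o)$ is invertible, the claim on $f_{i+1}$ holds, and $E_i(o)$ has kernel $\langle y_1(o)\rangle$. Let $\ph(o)=c\,y_1(o)$. By (1), $\Lambda_{i+1}=E_i(y_1-\ph/c)$. Hence $\partial_\e\Lambda_{i+1}(o)=-E_i(o)\partial_\e\ph(o)/c$, which has rank $2$ by Lemma \ref{short}.

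Since $N_i$ is invertible, $\Psi_{i+1}$ has rank $3$ in its first argument. For the other arguments this follows inductively from (T1).
\end{proof}

Call a tower \emph{complete} if it has height $t$ and $\delta_t=0$. For such a tower put $S_t=1$, $S_i=H_iS_{i+1}^P$ and $G=S_1^Pg$. Iterating (T1) gives $S_1^Pv=\Psi_t(y_1,\ldots,y_{t-1})$, so $G=\Lambda_t$. By Lemma \ref{tower}(1),
\begin{equation}\label{cycle}
C^iG=S_i\Lambda_i\in V^3\quad(1\leq i\leq t),\qquad C^tG=G.
\end{equation}
Let $W$ be the $\F_q$-span of the entries of all $C^iG$. The map $C$ permutes $W$. Each $w\in W$ equals $\Theta^w(y_1,\ldots,y_t)$ for a unique tensor $\Theta^w$ with constant coefficients: this holds for the entries of $G$, and $C$ rotates the arguments and takes $P$-th roots of the coefficients.

For a tensor $\Theta$ of length $t$, write $\Theta_i=\Theta(u_1,\ldots,u_i,y_{i+1},\ldots,y_t)$. For $0\leq i<t$ the tensor $\Theta^w_i$ is $P$-linear, and
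\begin{equation}\label{shift}
(\partial_\e\Theta^w_i)(u_1,\ldots,u_i)=(\Theta^{Cw}_{i+1})^{[P]}(\e,u_1,\ldots,u_i).
\end{equation}
We consider the following properties, where $\mathbf u=(u_1,\ldots,u_{i-1})$:
\begin{itemize}
\item[$(I_i)$] $\Theta^w_i(\mathbf u,\Psi_i(\mathbf u))=0$ for all $w\in W$.
\end{itemize}
Taking $i=0$ and $\e=v$ in (\ref{shift}) shows that $(I_1)$ always holds.

\begin{lemma}\label{finish}
If there is a complete tower satisfying $(I_1),\ldots,(I_t)$, then $B=\B(U)$ for an $\F_P$-subspace $U$ of dimension $t+1$.
\end{lemma}
\begin{proof}
Consider the space of all scalar multilinear functions $\Theta$ of length $t$ over $\F_q(x)$ with $\Theta_i(\mathbf u,\Psi_i(\mathbf u))=0$ for $1\leq i\leq t$. If $\Theta_{i-1}=0$, then $\Theta_i(\mathbf u,\cdot\,)$ vanishes at $y_i$ and at $\Psi_i(\mathbf u)$, so $\Theta_i=c\,\Phi_i(\mathbf u)\cdot u_i$. By Lemma \ref{tower}(4), $c$ is a polynomial in $\mathbf u$, and by its degree it lies in $\F_q(x)$. Thus each of the successive conditions $\Theta_0=0,\ldots,\Theta_t=0$ lowers the dimension by at most one. As the $\Theta^w$ have constant coefficients, $s:=\dim W\leq t+1$.

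The map $C$ is semilinear on $W$ with respect to a generator of $\mathrm{Gal}(\F_q/\F_P)$, and $C^t=1$. By Galois descent, $W$ has a basis $\lambda_1,\ldots,\lambda_s$ fixed by $C$. Write $G=\sum\lambda_az_a$ with $z_a\in\F_q^3$, so that $C^iG=\sum\lambda_az_a^{[1/P^i]}$. The entries of these vectors span $W$, so the $z_a$ are independent over $\F_P$. Let $U$ be their $\F_P$-span, and put $l_a=z_a\cdot x$. From $y_i\cdot C^iG=0$ and Lemma \ref{redei} we get
$$\sum_a\lambda_al_a^{P^i}=0\quad(0\leq i<t),\qquad \sum_a\lambda_al_a^{q}=S_1^PR=-\sum_a\lambda_a^Pl_a.$$

The Moore determinant $\Delta=\det(l_a^{P^i})_{0\leq i<s}$ is, up to a non-zero constant, the product of the forms $z\cdot x$, where $z$ runs over representatives of the one-dimensional $\F_P$-subspaces of $U$ \cite[Lemma 3.51]{ln}. In particular $\Delta\neq0$, which forces $s=t+1$. Moreover, $(\lambda_a)$ is $c$ times the vector of cofactors of the last row, for some $c\in\F_q(x)^*$. The $P$-th powers of these cofactors are, up to a common sign, the cofactors of the first row. So $c\Delta=S_1^PR=\pm c^P\Delta$, and $c$ is constant. Hence $R$ divides $\Delta$, and $B\subseteq\B(U)$.

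Suppose that $0\neq z\in U$ defines a point outside $B$. Each of the $q+1$ lines through it contains a point of $B$. This gives $q+1$ distinct non-zero elements of $U/\F_Pz$, a group of order $q$. So $B=\B(U)$.
\end{proof}

\subsection{Case 1: $P\geq3$}

Call a tower \emph{reduced} if all $H_i$ are squarefree, all $\Phi_i$ are primitive, and $(P-2)\delta_i<q_i$ for all $i$. By Lemmas \ref{redei} and \ref{theta}, $\ph$ forms a reduced tower of height $1$. A reduced tower of height $t$ is complete. We use induction on the height, and so assume:
\begin{itemize}
\item[(H)] $P\geq3$, and a reduced tower of height $j<t$ is given.
\end{itemize}

We shall use the following consequence of (F1), valid in any tower of height greater than $i$. Let $\Theta,\Theta'$ be tensors of lengths $i$ and $i+1$, with $\Theta'^{[P]}(x,u_1,\ldots,u_i)$ a multiple of $\Theta(u_1,\ldots,u_i)$. Then
\begin{equation}\label{polar}
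\Theta(u_1,\ldots,u_{i-1},\Psi_i)=0\quad\Longrightarrow\quad\Theta'(u_1,\ldots,u_i,\Psi_{i+1})=0.
\end{equation}
Here $\Psi_i$ stands for $\Psi_i(u_1,\ldots,u_{i-1})$, and similarly for $\Psi_{i+1}$. Indeed, the quadratic form $\Theta'^{[P]}(\e,u_1,\ldots,u_{i-1},M_i\e)$ vanishes at $\e=x$, and hence identically. Starting from Lemma \ref{tower}(1), this gives
\begin{equation}\label{kernel}
\Phi_a(u_1,\ldots,u_{i-1},\Psi_i,y_{i+1},\ldots,y_{a-1})=0\qquad(1\leq i<a\leq j).
\end{equation}

\begin{lemma}\label{stat}
The vector $\Lambda_j$ is stationary along $v$.
\end{lemma}
\begin{proof}
Suppose not, and let $\kappa$ be as in (F3). As $y_j$ consists of $P$-th powers and is orthogonal to $\Lambda_j$, the coefficient of $\tau^\kappa$ in $\Lambda_j(x)\times\Lambda_j(x+\tau v)$ is $\Omega y_j$ for a form $\Omega\neq0$. If $x$ is on $b^\perp$, then so is $x+\tau v$. By Lemma \ref{tower}(2), it follows that $\Omega=RF$ for a form $F$. Now $\deg\Lambda_j=\delta_j+(q-q_j)/(P-1)$ and $(P-2)\delta_j<q_j$, so
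$$\deg\Omega=2\deg\Lambda_j-q_j+\kappa(P\delta-1)<\frac{2q}{P-1}+\kappa P\delta.$$
Therefore
\begin{equation}\label{budget}
0\leq\deg F<\frac{2q}{P-1}+(\kappa-1)P\delta-q.
\end{equation}
This excludes $\kappa=1$. It also excludes $P\geq5$, because $\kappa\leq P/2$ and $P\delta<q/(P-2)$.

There remains $P=4$, $\kappa=2$. If $j=1$, then $\deg F=6\delta-3q/4-3<0$, so $j\geq2$. In the notation of (F3), the non-zero entries of $\Omega y_j$ have the form $a^2D_2f$, where $a$ is an entry of $\Lambda_j$ and $f$ is a ratio of entries, so that $D_1f=0$. Hence $\partial_v\Omega=0$. Also $\partial_vR=0$, so $\nabla F\cdot\ph^{[4]}=0$. Since $\deg F$ is odd, $\nabla F\neq0$. Write
$$\nabla F=\sum x_1^{i_1}x_2^{i_2}x_3^{i_3}\,c_{i_1i_2i_3}^{[4]},\qquad 0\leq i_1,i_2,i_3<4.$$
Each $c_{i_1i_2i_3}$ is orthogonal to $\ph$, and by (\ref{budget}) has degree less than $\delta-q/12$. But Lemma \ref{degree}, with $E=\Phi_2$ and $s=1$, shows that a non-zero one has degree at least $\delta-\delta_2>\delta-q/32$, a contradiction.
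\end{proof}

The next lemma will allow us to free the arguments of $\Phi_j$ one at a time. In it, $\ph$, $\delta$ and $y$ denote general data over $K$.

\begin{lemma}\label{lift}
Let $P\geq 3$, let $Q,r\geq P$ be powers of $P$, and put $y=x^{[Q]}$. Let $\ph$ be a vector of forms of degree $\delta$ over $K$ with $\ph\times y$ primitive. Assume that:
\begin{enumerate}
\item[(a)] $H\ph=Mx$, where $H\in\F_q[x]$ is a squarefree form and $M$ is a non-singular matrix of forms of degree $Pm$ in $K[x^{[P]}]$;
\item[(b)] there is a matrix $E$ as in Lemma \ref{degree}, with this $m$ and with $\sigma=Q/P$;
\item[(c)] $Y$ is a $3\times3$ matrix of forms of degree $\nu\leq(Q+r)/(P-1)$, of rank $2$, with $Y\ph=0$ and $Y^Tx^{[r]}=0$;
\item[(d)] $Yy$ is stationary along $M^{-1}y$.
\end{enumerate}
Then $\rho Yu=L(Mx\times u)$ for a homogeneous $\rho\in K(x)^*$ and a matrix $L$ over $K(x^{[P]})$.
\end{lemma}
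\begin{proof}
Put $Z=YM$. If $Z\e$ is stationary along $\e$, then the conclusion follows from Lemma \ref{straight}(2), since $M^T(Mx\times M\e)=(\det M)\,x\times\e$. Suppose that it is not, and let $\kappa$ be as in (F3).

Let $\eta=\deg H$, so that $\delta=Pm+1-\eta$. By (F2), $N=\adj M/H^P$ is a polynomial matrix, of degree $P(2m-\eta)$. Let $Y_\kappa(\e)$ be the coefficient of $\tau^\kappa$ in $Y(x+\tau\e)$. The vector $\Gamma(\e)$ of Lemma \ref{straight}(1) is $YM\e\times Y_\kappa(\e)M\e$. Substituting $\e=Nu$ and removing a scalar factor, we obtain
$$Yu\times Y_\kappa(Nu)u=\Gamma'(u)\,x^{[r]},$$
as both factors are orthogonal to $x^{[r]}$. The polynomial $\Gamma'$ is non-zero, of degree $\kappa+2$ in $u$ and of degree $2\nu-\kappa-r+\kappa P(2m-\eta)$ in $x$.

By Lemma \ref{straight}(1), $\Gamma'(u+\tau\ph)=\Gamma'(u)$, and by (d), $\Gamma'(y)=0$. So $\Gamma'$ vanishes on $\langle\ph,y\rangle$, and it is divisible by $(\ph\times y)\cdot u$. Applying Lemma \ref{degree} to the quotient gives
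$$2\nu-\kappa-r+\kappa P(2m-\eta)-Q-\delta\geq(\kappa+1)(\delta-m),$$
and therefore
\begin{equation}\label{key}
(P-1)\nu\leq Q+r<2\nu+\big((\kappa-2)P+\kappa+1\big)m-(\kappa P-\kappa-2)\eta.
\end{equation}
For $\kappa=1$ the right side is $2\nu-(P-2)m-(P-3)\eta\leq2\nu$, a contradiction.

Let $2\leq\kappa\leq P/2$. Lemma \ref{degree}, applied to a non-zero entry of $Yu$, gives $\nu\geq\delta-m$, so $(P-1)m\leq\nu+\eta$. In (\ref{key}), the coefficient of $m$ is at most $(P-1)(P-2)/2$, while $\kappa P-\kappa-2\geq(P-2)/2$. So the right side is at most $(P+2)\nu/2$. As $P\geq4$, this is again a contradiction.
\end{proof}

\begin{lemma}\label{rho}
There is a homogeneous $\rho\in\F_q(x)^*$ such that $\rho\Phi_j$ is $P$-linear and $\partial_v(\rho\Lambda_j)=0$.
\end{lemma}
\begin{proof}
First let $j=1$, and put $Z\e=\ph\times\partial_\e\ph$. Then $Zx=0$, and $Z$ has rank $2$ by Lemma \ref{short}. By Lemma \ref{theta}, $Zv=fA$ with $f\neq0$. Suppose that $Z\e$ is not stationary along $\e$. By Lemmas \ref{stat} and \ref{straight}(1), $\Gamma(\e)$ vanishes on $\langle x,v\rangle$. So it is divisible by $g\cdot\e$, which has degree $P\delta+1$ in $x$. Since $\Gamma$ has degree less than $4\delta$ in $x$, we must have $P=3$ and $\kappa=1$. But then $\Gamma=\det(\ph,\partial_\e\ph,\partial_\e^2\ph)\,\ph$, and the determinant has degree only $3\delta-3$, a contradiction. Lemma \ref{straight}(2) with $\e=v$ now shows that a non-zero multiple of $A$ equals $Lg$, as required.

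Now let $j\geq2$, and put
$$\Theta_i=\Phi_j(u_1,\ldots,u_i,y_{i+1},\ldots,y_{j-1}),\qquad K_i=\F_q(u_1,\ldots,u_{i-1}).$$
We show by induction on $i=1,\ldots,j-1$ that
\begin{equation}\label{depth}
\rho_i\Theta_i=L_i(M_ix\times u_i),
\end{equation}
with $\rho_i\in K_i(x)^*$ homogeneous and $L_i$ a matrix over $K_i(x^{[P]})$. We apply Lemma \ref{lift} over $K_i$, with $\Psi_i$, $H_i$, $M_i$, $q_i$, $q_j$ in the roles of $\ph$, $H$, $M$, $Q$, $r$. For $E$ and $Y$ we take $\Phi_{i+1}$ and $\Theta_i$, as linear functions of $u_i$. Conditions (a)--(c) follow from Lemma \ref{tower}(4), from (\ref{kernel}), and from
$$(P-1)\deg\Theta_i=q_i-q_j+(P-1)\delta_j<q_i+q_j.$$
For the rank of $Y$, note that $\Phi_{j-i+1}(\,\cdot\,,y_2,\ldots,y_{j-i})$ has rank $2$ by the proof of Lemma \ref{tower}, and apply (T1) $i-1$ times.

It remains to check (d). For $i=1$, (T2) shows that $M_1v$ is a multiple of $y_1$, so (d) is Lemma \ref{stat}. For $i\geq2$, the induction hypothesis shows that $Yy_i=\Theta_{i-1}$ is stationary along $a=M_{i-1}^{-1}u_{i-1}$. Raising the coefficients of (\ref{kernel}) for $\Phi_{i+1}$ to the power $P$ gives
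$$\Phi_{i+1}^{[P]}(\e,u_1,\ldots,u_{i-2},M_{i-1}\e)=0.$$
With $\e=a$ this says that $M_ia\times y_i=0$. So (d) holds, and (\ref{depth}) is proved.

Put $\rho=\rho_1$. If $\rho\Theta_{i-1}$ is $P$-linear, compare it with $\rho_i\Theta_{i-1}$, which is $P$-linear by (\ref{depth}). By (F1) and Lemma \ref{tower}(3), $\rho_i/\rho\in K_i(x^{[P]})$, so $\rho\Theta_i$ is $P$-linear too. Hence $\rho\Phi_j=\rho\Theta_{j-1}$ is $P$-linear. Finally, $\partial_v(\rho\Lambda_j)=L_1(M_1v\times y_1)=0$.
\end{proof}

\begin{lemma}\label{extend}
The tower extends to a reduced tower of height $j+1$.
\end{lemma}
\begin{proof}
Write $\mathbf u=(u_1,\ldots,u_{j-1})$. Multiplying $\rho$ by a suitable $P$-th power, we obtain
$$H\Phi_j(\mathbf u)=\Phi^{[P]}(x,\mathbf u),$$
where $\Phi$ is a tensor of length $j$ whose coefficients have no common factor. Since $\Phi_j$ is primitive, $H$ is a form, say of degree $\eta$. Differentiation gives
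\begin{equation}\label{modH}
\Phi^{[P]}(\e,\mathbf u)\equiv(\partial_\e H)\,\Phi_j(\mathbf u)\pmod H,
\end{equation}
so $H$ is squarefree. By (F2), $H^P$ divides $H^2\Lambda_j\times\partial_\e\Lambda_j$, and so $H$ divides $\Lambda_j\times\partial_\e\Lambda_j$. By Lemma \ref{tower}(3), the coefficients of this last vector vanish at $o$, and two of them have independent linear terms there. Hence $H(o)\neq0$.

Let $E$ be the matrix of $\Phi(\mathbf u,\cdot\,)$. We have $E^Ty_{j+1}=0$. Also $E\Psi_j=0$, by Lemma \ref{rho} if $j=1$ and by (\ref{polar}) if $j\geq2$. Its rank is $2$, by Lemma \ref{theta} if $j=1$ and by Lemma \ref{tower}(4) if $j\geq2$. As $\Psi_j$ is primitive,
$$\adj E=D\,\Psi_j\,y_{j+1}^T\qquad\mbox{with }0\neq D\in\F_q[x,\mathbf u].$$

We claim that $H$ divides $D$. For $j=1$ this is immediate from (\ref{modH}). Let $j\geq2$, and work over the fraction field of $\F_q[x]$ modulo a prime factor of $H$. Suppose that $E$ has rank $2$ there. By (\ref{modH}), $E'=\Phi_j(u_1,\ldots,u_{j-2},\cdot\,)$ also has rank $2$, and its kernel is spanned by $\Psi_j^{[P]}(\e,u_1,\ldots,u_{j-2})$. Over this field, factor $\Psi_j$ as a scalar multilinear function of the $u_a$, $a\in I$, times a primitive multilinear vector in the remaining arguments. Since $E'$ has rank $2$, we have $j-1\notin I$. The kernel of $E'$ depends neither on $\e$ nor on the $u_a$ with $a\in I$. Comparing with its spanning vector, we find that $1\in I$, and that $a+1\in I$ whenever $a\in I$. So $j-1\in I$, a contradiction. This proves the claim.

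Now $P\deg\Phi=q_j+\delta_j+\eta-1$, and the claim gives $\eta\leq2\deg\Phi-\delta_j-q_{j+1}$. Together these say that
\begin{equation}\label{bound}
(P-2)(\delta_j+\eta)\leq q_j-2.
\end{equation}
Since $y_{j+1}\cdot\Phi=0$, we can write $\Phi=\Psi_{j+1}\times y_{j+1}$ for a tensor $\Psi_{j+1}$, of degree $\delta_{j+1}=(\delta_j+\eta-1)/P$. The difference $H\Psi_j(\mathbf u)-\Psi_{j+1}^{[P]}(x,\mathbf u)$ is a polynomial multiple of $y_j$. By (\ref{bound}) its degree is less than $q_j$, so it is zero. Thus (T1) holds with $H_j=H$, and (T2) holds by Lemma \ref{rho}. By Lemma \ref{tower}(4), $\Phi_{j+1}=\Phi$ is primitive, and (\ref{bound}) gives $(P-2)\delta_{j+1}<q_{j+1}$.
\end{proof}

\begin{theorem}\label{case1}
Theorem \ref{plane} holds if $P\geq3$.
\end{theorem}
\begin{proof}
Lemma \ref{extend} yields a complete tower. By (\ref{shift}) with $\e=x$ and by (\ref{polar}), $(I_i)$ implies $(I_{i+1})$ for $i<t$. Now apply Lemma \ref{finish}.
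\end{proof}

\subsection{Case 2: $P=2$}

Here (F1) is not available, but Lemma \ref{count} holds with equality.

\begin{lemma}\label{binary}
If $P=2$, then $\delta=q/4$, and the following hold.
\begin{enumerate}
\item[(1)] $\theta=S^2$ for a form $S$ of degree $q/4-1$. If $b$ is ordinary, then $T_b$ is a constant multiple of $S\psi_b$ on $b^\perp$.
\item[(2)] No non-zero polynomial vector of degree less than $q/2$ is orthogonal to $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b$ be ordinary. The form $\psi_b$ has degree $2\delta+1\leq q/2+1$ and vanishes at all secants through $b$. By Lemma \ref{count}, $\delta=q/4$, there are exactly $q/2+1$ such secants, and $\psi_b$ is squarefree. Then $\sum(r-1)=\delta-1$, so $T_b$ is a constant multiple of $h_b\psi_b$.

By Lemma \ref{theta}, the differential form $\theta\,g\cdot dx$ is a square times an exact form, so it is closed. So is $g\cdot dx$, since $g=\ph^{[2]}\times x$. Hence $\nabla\theta$ is a multiple of $g$, and by its degree it is zero. So $\theta=S^2$, and by (\ref{online}) $S$ is a constant multiple of $h_b$ on $b^\perp$. This proves (1).

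Let $c\cdot v=0$ with $\deg c<q/2$. As $\psi_b$ is squarefree, $v=\ph^{[2]}$ has no zero on $b^\perp$. Its two coordinates in the vector plane $b^\perp$ are thus coprime of degree $q/2$. So on this line $c$ is orthogonal to that plane, and in particular to $x$. There are more than $q$ ordinary points, so $c\cdot x=0$ identically. Then $c$ is a polynomial multiple of $g$, and so $c=0$.
\end{proof}

\begin{lemma}\label{bintower}
If $P=2$, there is a complete tower.
\end{lemma}
\begin{proof}
Let $W_0$ be the space of forms of degree $q-1$ whose restriction to each $b^\perp$ is a constant multiple of $S^2\psi_b$. It contains the entries of $S^2g$. Let $w\in W_0$. Since $v$ is tangent to each $b^\perp$ and $\partial_v(S^2g)=0$, the form $\partial_vw$ is divisible by $R$. Its degree is $3q/2-2$, so it is zero. Writing $w=c^{[2]}\cdot x+c_0^2x_1x_2x_3$, we conclude that $c_0=0$ and $w\in V$. The form $Cw$ has degree $q-1$, and it lies in $W_0$ by (\ref{Cline}) and Lemma \ref{binary}(1). (If $b$ is not ordinary, then $w$ and $Cw$ vanish on $b^\perp$.)

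Write the three exponents of a monomial of $w$ with $t$ binary digits each. The map $C$ rotates these digits, and all $C^iw$ are $2$-linear. So in every position exactly one exponent has digit $1$; that is, $w$ is multilinear in $y_1,\ldots,y_t$. Apply this to $C(S^2g)=S\ph\times y_1$. As $\deg S\ph<q/2$, we get $S\ph=\Psi(y_2,\ldots,y_t)$ for a tensor $\Psi$ with constant coefficients.

Put $\Psi_t=\Psi^{[2]}$ and $H_1=S$. For $2\leq i<t$, put $H_i=1$ and define $\Psi_i$ by (T1). Then (T1) also holds for $i=1$, and $S(o)\neq0$ by Lemma \ref{short}. Finally, $H_i\Lambda_i=C^i(S^2g)$ by induction, which gives (T2).
\end{proof}

\begin{theorem}\label{case2}
Theorem \ref{plane} holds if $P=2$.
\end{theorem}
\begin{proof}
Take the tower of Lemma \ref{bintower}. By Lemma \ref{finish}, it suffices to show that $(I_i)$ implies $(I_{i+1})$ for $i<t$. By (\ref{shift}), we must prove that
$$F(\e)=(\partial_\e\Theta_i^w)(u_1,\ldots,u_{i-1},M_i\e)$$
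vanishes for all $w\in W$. This is a quadratic form in $\e$ and in each $u_a$, with coefficients in $\F_q[x^{[2]}]$ of degree $2q_i-4$. By $(I_i)$, $F(x)=0$. Hence
$$F(\e)=c\cdot\e^{[2]}\quad\mbox{with}\quad c\cdot x^{[2]}=0.$$

Let $i=1$. As $M_1v$ is a multiple of $y_1$ and $\partial_vw=0$, we have $F(v)=0$. So $c$ is a polynomial multiple of $g^{[2]}$, of degree $q-4$, and thus $c=0$.

Let $i\geq2$, and substitute $u_{i-1}=M_{i-1}\e'$ with $\e'$ indeterminate. By (\ref{shift}) and $(I_i)$, we have $\partial_{\e'}\Theta^w_{i-1}=0$. Applied to the entries of $C^{i+1}G=\Lambda_{i+1}$, property $(I_i)$ gives $M_i\e'\times y_i=0$. Together these show that $F(\e')=0$. So $c$ is a multiple of $(x\times\e')^{[2]}$, and since $c$ is quadratic in $\e'$, the multiplier does not involve $\e'$. Hence each entry of $c$ is linear in $u_{i-1}^{[2]}$, and vanishes for $\e'=x$, that is, for $u_{i-1}=H_{i-1}\Psi_{i-1}$.

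If $c\neq0$, we thus have a non-zero polynomial vector $c'$, of degree $2q_i-4$ in $x$ and quadratic in each of $u_1,\ldots,u_{i-2}$, such that
$$c'\cdot\big(\Psi_{i-1}(u_1,\ldots,u_{i-2})\big)^{[2]}=0.$$
Put $s=2^{i-2}$. Raise all coefficients in $\F_q[x]$ to the power $s$, and replace $u_a$ by $x^{[s/2^a]}+\tau u_a$. By (T1), $\Psi_{i-1}$ becomes a non-zero multiple of $\ph$ at $\tau=0$. So the lowest coefficient in $\tau$ of the transformed $c'$ is a non-zero vector orthogonal to $v$. Its degree in $x$ is at most $s(2q_i-4)+2(s-1)<q/2$, contradicting Lemma \ref{binary}(2).
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{plane}]
Lemma \ref{short} and Theorems \ref{case1} and \ref{case2} prove Theorem \ref{plane} for all $q$. By Lemma \ref{allk}, a small minimal $k$-blocking set $B$ in $\PG(n,q)$ contains an $\F_p$-linear $k$-blocking set, and by minimality it is equal to that set.
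\end{proof}

\begin{corollary}
A small minimal $k$-blocking set in $\PG(n,q)$ has at most $(pq^k-1)/(p-1)$ points, and every subspace meets it in $0$ points or in $1\pmod p$ points.
\end{corollary}
\begin{proof}
By Lemma \ref{allk} and minimality, the set is $\B(U)$ with $|U|=pq^k$. The second statement holds for all $\F_p$-linear sets; for $p>2$ it was proved in \cite{sw}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ball} S. Ball, The number of directions determined by a function over a finite field, \emph{J. Combin. Theory Ser. A} 104 (2003), 341--350.
\bibitem{blok} A. Blokhuis, On the size of a blocking set in $\PG(2,p)$, \emph{Combinatorica} 14 (1994), 111--114.
\bibitem{bbbss} A. Blokhuis, S. Ball, A.E. Brouwer, L. Storme and T. Sz\H{o}nyi, On the number of slopes of the graph of a function defined on a finite field, \emph{J. Combin. Theory Ser. A} 86 (1999), 187--196.
\bibitem{hm} N.V. Harrach and K. Metsch, Small point sets of $\PG(n,q^3)$ intersecting each $k$-subspace in $1$ mod $q$ points, \emph{Des. Codes Cryptogr.} 56 (2010), 235--248.
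\bibitem{lsv} M. Lavrauw, L. Storme and G. Van de Voorde, A proof of the linearity conjecture for $k$-blocking sets in $\PG(n,p^3)$, $p$ prime, \emph{J. Combin. Theory Ser. A} 118 (2011), 808--818; arXiv:1201.3296.
\bibitem{ln} R. Lidl and H. Niederreiter, \emph{Finite Fields}, 2nd ed., Cambridge University Press, 1997.
\bibitem{lun} G. Lunardon, Normal spreads, \emph{Geom. Dedicata} 75 (1999), 245--261.
\bibitem{mps} F. Mazzocca, O. Polverino and L. Storme, Blocking sets in $\PG(r,q^n)$, \emph{Des. Codes Cryptogr.} 44 (2007), 97--113.
\bibitem{pp} P. Polito and O. Polverino, On small blocking sets, \emph{Combinatorica} 18 (1998), 133--137.
\bibitem{pol} O. Polverino, Small blocking sets in $\PG(2,p^3)$, \emph{Des. Codes Cryptogr.} 20 (2000), 319--324.
\bibitem{stw} L. Storme and Zs. Weiner, On $1$-blocking sets in $\PG(n,q)$, $n\geq3$, \emph{Des. Codes Cryptogr.} 21 (2000), 235--251.
\bibitem{sz08} P. Sziklai, On small blocking sets and their linearity, \emph{J. Combin. Theory Ser. A} 115 (2008), 1167--1182.
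\bibitem{szdir} P. Sziklai, Functions determining few directions: the final missing case, preprint, arXiv:2610.28002 (2026).
\bibitem{sz26} P. Sziklai, The Linearity Conjecture, preprint, arXiv:2610.30503 (2026).
\bibitem{szonyi} T. Sz\H{o}nyi, Blocking sets in Desarguesian affine and projective planes, \emph{Finite Fields Appl.} 3 (1997), 187--202.
\bibitem{sw} T. Sz\H{o}nyi and Zs. Weiner, Small blocking sets in higher dimensions, \emph{J. Combin. Theory Ser. A} 95 (2001), 88--101.
\bibitem{vdv} G. Van de Voorde, On the linearity of higher-dimensional blocking sets, \emph{Electron. J. Combin.} 17 (2010), R174.
\bibitem{weiner} Zs. Weiner, Small point sets of $\PG(n,q)$ intersecting each $k$-space in $1$ modulo $\sqrt q$ points, \emph{Innov. Incidence Geom.} 1 (2005), 171--180.
\end{thebibliography}
\end{document}
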